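# Finiteness of the rational isolated $j$-invariants of $X_1(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that only finitely many rational numbers are $j$-invariants of isolated points on the curves $X_1(n)$, $n\ge1$. This answers the degree one case of a question of Bourdon, Ejder, Liu, Odumodu and Viray. The result is effective and also holds for $X_0(n)$. We also prove the optimal bound $\exp E(F)_{\rm tors}\ll[F:\mathbb Q]^{1/2}$ for non-CM elliptic curves with rational $j$-invariant. The main step shows that if a non-CM curve over $\mathbb Q$ has non-surjective Galois representation modulo one large prime, then Galois acts transitively on its points of order $n$ for every $n$.

## 1. Introduction

A closed point $x$ of a smooth projective geometrically connected curve $Y/\mathbb Q$ is *$\mathbb P^1$-parameterized* if $h^0(Y,x)\ge2$. It is *isolated* if it is parameterized neither by $\mathbb P^1$ nor by a positive rank abelian subvariety of the Jacobian. Bourdon, Ejder, Liu, Odumodu and Viray [BELOV] asked whether the isolated points of all the curves $X_1(n)$ have only finitely many $j$-invariants of each degree.

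### Previous results

For rational $j$-invariants, finiteness follows from Serre's uniformity conjecture [BELOV], which is open. Terao [Te] determined the set assuming a conjecture of Zywina. Unconditionally, finiteness was known in these cases:

- points of odd degree (Bourdon, Gill, Rouse and Watson [BGRW]);
- prime power levels (Ejder [Ej], Bourdon and Ejder [BE]);
- levels $p^aq^b$ (Bourdon [Bo]).

For non-CM curves $E/F$ with $j(E)\in\mathbb Q$, the best torsion bounds were
$$\exp E(F)_{\rm tors}\ll_\epsilon[F:\mathbb Q]^{1/2+\epsilon},\qquad \#E(F)_{\rm tors}\ll_\epsilon[F:\mathbb Q]^{1+\epsilon}.$$
They are due to Bourdon [Bo], improving on Clark–Pollack and Bourdon–Genao.

### New results

We remove the restriction on the level, and we remove the $\epsilon$.

**Theorem A.** *There is a finite, effectively computable set $\Sigma\subset\mathbb Q$ with the following property. Let $n\ge1$, and let $Y$ be $X_1(n)$, $X_0(n)$, or any quotient of $X_1(n)$ by a group of diamond operators. Then every closed point $x\in Y$ with $j(x)\in\mathbb Q\smallsetminus\Sigma$ is $\mathbb P^1$-parameterized. In particular, there are only finitely many rational isolated $j$-invariants.*

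**Theorem B.** *Put $M=2^5\cdot3^3\cdot5^2\cdot7^2\cdot11\cdot13\cdot17\cdot19$.*

1. *If $x\in X_1(n)$ and $j(x)\in\mathbb Q\smallsetminus\Sigma$, then $\deg x=\deg f\cdot\deg f(x)$ for the natural map $f:X_1(n)\to X_1(\gcd(n,M))$.*
2. *There is an effective absolute constant $C$ such that every non-CM elliptic curve $E$ over a number field $F$ with $j(E)\in\mathbb Q$ satisfies*
$$\exp E(F)_{\rm tors}\le C\,[F:\mathbb Q]^{1/2},\qquad\#E(F)_{\rm tors}\le C^2\,[F:\mathbb Q].$$

These theorems prove Hypotheses 2 and 4 of [Bo] for $d=1$. The bound on the exponent is optimal up to the constant, since a point of order $n$ on a curve over $\mathbb Q$ has degree at most $n^2$. Improving the second bound to $o([F:\mathbb Q])$ would prove Serre's uniformity conjecture, since $[\mathbb Q(E[q]):\mathbb Q]<2q^2$ when the mod $q$ image normalizes a Cartan subgroup.

Both theorems rest on the following.

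**Theorem C.** *There is an effective absolute constant $Q\ge 37$ with the following property. Let $E/\mathbb Q$ be a non-CM elliptic curve whose mod $q$ representation is not surjective for some prime $q>Q$. Then for every $n\ge1$, the group $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts transitively on the points of order $n$ of $E$.*

Some special cases were known, with the better constant $37$. Lemos [Le1, Le2] excluded rational isogenies and split Cartan normalizers. The case $n=q$ is due to Le Fourn–Lemos [LFL] for large $q$ and to Furio–Lombardo [FL] for $q>37$. Our constant $Q$ is very large, and we do not compute $\Sigma$.

### Method

The outline of the proof of Theorem C is that of Bilu and Parent [BP], also used in [LFL]. One proves that $j$ is an integer by Mazur's method [Maz], bounds it by Runge's method, and contradicts an isogeny estimate. Bourdon [Bo] observed rank zero quotients for several entanglement curves and suggested trying formal immersions.

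The difficulty is to obtain a formal immersion for an arbitrary intransitive Galois image. Intransitivity gives differentials coming from $X_1(n)$, but their first Fourier coefficients are exponential sums that need not be units. We instead transfer a Galois-invariant function on torsion points to other representations of $\mathrm{GL}_2$ (Lemma 3.4). This is in the spirit of Chen's isogeny as used by Darmon and Merel [DM]. We then use Selberg's spectral gap to show that these representations occur in the rank zero part of the Jacobian (Proposition 4.2).

All implied constants below are absolute and effective.

## 2. Galois orbits of torsion points

Let $\mathcal G_n=\mathrm{GL}_2(\mathbb Z/n)$, and let $V_n$ be the set of column vectors of order $n$ in $(\mathbb Z/n)^2$. We use the Chinese remainder theorem without comment. Let $\mathcal V_n$ be the unitary representation of $\mathcal G_n$ on complex functions on $V_n$. Let $\mathcal V_{n,\chi}$ be the subspace on which the scalars act by the character $\chi$.

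A function is *new* if it sums to zero on every fibre of $V_n\to V_{n/p}$, for every prime $p\mid n$. Identifying functions with their pullbacks, we have
$$\mathcal V_n=\bigoplus_{d\mid n}\mathcal V_d^{\rm new},\qquad\mathcal V_n^{\rm new}=\bigotimes_{p^k\parallel n}\mathcal V_{p^k}^{\rm new}.\tag{2.1}$$

Let $E/\mathbb Q$ be non-CM. Let $G_n\subset\mathcal G_n$ be generated by $-1$ and the image of Galois on $E[n]$. Call $n$ *essential* if $G_n$ fixes a nonzero new function. By (2.1), $G_n$ is transitive on $V_n$ if and only if no divisor $d>1$ of $n$ is essential.

Call a prime $q$ *exceptional* if $q>37$ and the mod $q$ representation is not surjective. By Serre, Mazur, and Bilu–Parent–Rebolledo (see [BPR] and [LFL, Theorem 1.1]), the image then lies in the normalizer $D_q$ of a non-split Cartan subgroup $C_q$. Write $N=N(E)$ for the product of the exceptional primes. There are finitely many by [Se2].

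The next lemma is essentially known; compare [Se2], [Sm], [Fu] and [Bo, §4.2].

**Lemma 2.1.** *Let $q$ be exceptional.*

1. *There are a divisor $\nu\le6$ of $q+1$ and a subgroup $I_q\subset\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ with these properties. It acts trivially on torsion of order prime to $q$. Its image mod $q$ contains the group $C_q^\nu$ of $\nu$-th powers. Its orbits on $V_{q^b}$ are unions of fibres of $V_{q^b}\to V_q$.*
2. *If $\ell$ is a prime with $v_\ell(j(E))<0$, then $\ell\equiv\pm1\pmod q$ and $q\mid v_\ell(j(E))$.*

*Proof.* The order of $D_q$ is prime to $q$. Elements of $D_q\smallsetminus C_q$ have trace zero and order dividing $2(q-1)$. Hence if an element of $D_q$ has its eigenvalues in $\mathbb F_q$, their ratio is $\pm1$.

Let $K/\mathbb Q_q^{\rm nr}$ be the minimal extension over which $E$ is semistable. Its degree $\nu$ lies in $\{1,2,3,4,6\}$ [Se2, §5.6]. Put $I_q=\operatorname{Gal}(\overline K/K)$. If the reduction were multiplicative or ordinary, the diagonal characters of $I_q$ on $E[q]$ would be the trivial and cyclotomic characters. The latter has order at least $(q-1)/6>2$, which is impossible.

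So the reduction is good and supersingular, and $I_q$ acts trivially on torsion prime to $q$. The reduced curve has an automorphism of order $\nu$. A supersingular curve has an automorphism of order $3$ only if $q\equiv-1\pmod 3$, and one of order $4$ only if $q\equiv-1\pmod 4$. Thus $\nu\mid q+1$.

Normalize the valuation by $v(q)=\nu$, and write $[q](X)=\sum c_iX^i$ in the formal group. We have $v(c_i)\ge\nu$ when $q\nmid i$. Suppose the Newton polygon from $(1,\nu)$ to $(q^2,0)$ has more than one segment. The last segment then starts at a point $(i,v(c_i))$ with $0<v(c_i)<\nu$, so $q\mid i$. Its slope has denominator divisible by $q$. This contradicts $q\nmid\#D_q$.

Hence points of order $q$ have valuation $\nu/(q^2-1)$. Moreover, for $0<v(y)<\nu$, the polygon of $[q](X)-y$ on $[0,q^2]$ is a single segment. By induction, points of order $q^b$ have valuation $\nu/(q^{2b-2}(q^2-1))$.

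The image of $I_q$ mod $q$ is tame, hence cyclic, and its order is divisible by $(q^2-1)/\nu>2(q-1)$. So it lies in $C_q$ and contains $C_q^\nu$. If $P$ has order $q^b$, then $q^{2b-2}$ divides $[K(P):K]$, while $[K(q^{b-1}P):K]$ is prime to $q$. Thus all $q^{2b-2}$ lifts of $q^{b-1}P$ are conjugate under $I_q$. This proves (1).

In (2) we have $\ell\ne q$, since the reduction at $q$ is potentially good. By the theory of the Tate curve, a Frobenius element at $\ell$ has eigenvalues $\pm(\ell,1)$ on $E[q]$. Also, inertia at $\ell$ has an element of order $q$ unless $q\mid v_\ell(j(E))$. Both claims follow. ∎

Since $\nu\mid q+1$, the group $C_q^\nu$ contains the scalars. We call its orbits on $\mathbb P^1(\mathbb F_q)$ *classes*. Each class has $(q+1)/\nu\ge7$ elements, and $D_q$ permutes the classes.

**Lemma 2.2.** *Let $n$ be essential.*

1. *Every prime $q>37$ dividing $n$ is exceptional, and $q^2\nmid n$.*
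2. *If $a\ge2$ and $p^{a+5}\mid n$, then some proper divisor of $n$ is essential and divisible by $p^{a+1}$.*

*In particular, the least essential integer greater than $1$, if there is one, divides $M_0N$, where $M_0=\prod_{p\le37}p^6$.*

*Proof.* (1) Write $n=q^bn'$ with $q\nmid n'$. Suppose the mod $q$ representation is surjective. The group $\mathrm{PSL}_2(\mathbb F_q)$ is not a subquotient of $\mathcal G_{n'}$. So the mod $q$ image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(E[n']))$ contains $\mathrm{SL}_2(\mathbb F_q)$. By [Se1, IV.3.4], its image mod $q^b$ contains $\mathrm{SL}_2(\mathbb Z/q^b)$. Invariant functions then come from $V_{n'}$, a contradiction. So $q$ is exceptional, and $b=1$ by Lemma 2.1.

(2) Write $n=p^kn'$ with $p\nmid n'$, and suppose there is no such divisor. Then every invariant function on $V_{p^{a+4}n'}$ comes from $V_{p^an'}$.

Fix $(v,v')\in V_{p^k}\times V_{n'}$. Let $H\subset G_n$ be the subgroup fixing $v'$ and $v\bmod p^a$. It is transitive on the $p^8$ lifts of $v\bmod p^a$ to $V_{p^{a+4}}$. The subgroup $H'=\{g\in H:g\equiv1\bmod p^2\}$ has index at most $p^2\varphi(p^2)<p^4$. So the $H'$-orbit of $v\bmod p^{a+4}$ has more than $p^4$ elements.

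For $a\le i<k$, consider the subgroup
$$W_i=\{(gv-v)/p^i\bmod p\ :\ g\in H',\ gv\equiv v\bmod p^i\}\subset\mathbb F_p^2.$$
The size of the orbit just considered is $\#W_a\cdots\#W_{a+3}$, so one of these four groups is $\mathbb F_p^2$. For $g\in H'$ we have $1+g+\dots+g^{p-1}\equiv p\pmod{p^2}$. Replacing $g$ by $g^p$ therefore shows $W_i\subset W_{i+1}$. Hence $W_{k-1}=\mathbb F_p^2$. So every $G_n$-orbit is a union of fibres of $V_n\to V_{n/p}$, and $n$ is not essential.

The last assertion follows from (1) and from (2) with $a=2$. ∎

## 3. Representations of $\mathrm{GL}_2(\mathbb Z/n)$

Put
$$S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad d_u=\begin{pmatrix}1&0\\0&u\end{pmatrix}.$$
In $\mathcal G_n$, let $U=\langle T\rangle$ and $A=\{d_u\}$. Then $AU$ is the stabilizer of $\binom10$. We write $\infty\in\mathbb P^1$ for the line through this vector.

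For a subgroup $H$, let $e_H$ be the averaging idempotent. For a character $\theta$ of $U$, put $e_\theta=\frac1n\sum_{u\in U}\theta(u)^{-1}u$. Conjugation by $A$ permutes the faithful characters of $U$ transitively. A representation is *generic* if $e_\theta$ is nonzero on it for one, and hence every, faithful $\theta$.

Let $\delta_\chi\in\mathcal V_{n,\chi}$ be a unit vector supported on the multiples of $\binom10$. It is fixed by $AU$. The representation $\mathcal V_{n,\chi}$ is induced from the action of the upper triangular group on $\mathbb C\delta_\chi$.

**Lemma 3.1.** *For faithful $\theta$, the space $e_\theta\mathcal V_{n,\chi}$ is spanned by $e_\theta S\delta_\chi$, and this vector has norm $n^{-1/2}$.*

*Proof.* If the second coordinate of $v\in V_n$ is not a unit, then $v$ has nontrivial stabilizer in $U$, so $e_\theta$ kills its indicator function. Every other $v$ is uniquely a scalar multiple of some $T^b\binom01$. In particular, the $n$ vectors $T^bS\delta_\chi$ are orthonormal. ∎

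For $p^k\parallel n$ and a line $x\in\mathbb P^1(\mathbb F_p)$, let $U_{p,x}\subset\mathcal G_{p^k}$ consist of the matrices $1+p^{k-1}X$, where $X\in M_2(\mathbb F_p)$ kills $x$ and has image in $x$. This group has order $p$. Let $e_{p,x}$ be its averaging idempotent. Then $ge_{p,x}g^{-1}=e_{p,gx}$, and
$$\Pi_n:=\prod_{p\mid n}(1-e_{p,\infty})=\sum_{\theta\text{ faithful}}e_\theta.$$

**Lemma 3.2.** *If $0\ne\phi\in\mathcal V_n^{\rm new}$, there are lines $x_p$ with $\prod_{p\mid n}(1-e_{p,x_p})\phi\ne0$.*

*Proof.* The groups $U_{p,x}$ generate a group that is transitive on each fibre of $V_{p^k}\to V_{p^{k-1}}$. For $k=1$ they generate $\mathrm{SL}_2(\mathbb F_p)$. For $k\ge2$, the group $U_{p,x}$ translates $v$ by $p^{k-1}x$ whenever $v\bmod p\notin x$, and there are at least two such lines.

So the map $\phi\mapsto((1-e_{p,x})\phi)_x$ is injective on $\mathcal V_{p^k}^{\rm new}$. A tensor product of injective maps is injective. ∎

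**Lemma 3.3.** *Let $H\subset\mathcal G_n$ be intransitive on $V_n$ and transitive on $V_d$ for every proper divisor $d$ of $n$. Suppose that for no prime $p\mid n$ does $H$ fix $\infty\in\mathbb P^1(\mathbb F_p)$. Then $\Pi_n\mathbf 1_O\ne0$ for some $H$-orbit $O\subset V_n$.*

*Proof.* It suffices to find an $H$-invariant $\phi$ with $\Pi_n\phi\ne0$. Every invariant function of mean zero is new. If $H$ is transitive on $\prod_{p\mid n}\mathbb P^1(\mathbb F_p)$, apply Lemma 3.2 and use $H$ to move $(x_p)$ to $(\infty,\dots,\infty)$.

Otherwise $n$ is squarefree, and there is an invariant unit vector $\phi\in\bigotimes_{p\mid n}\mathrm{St}_p$. Here $\mathrm{St}_p$ is the irreducible $p$-dimensional representation on functions of mean zero on $\mathbb P^1(\mathbb F_p)$. Suppose $\Pi_n\phi=0$. If $n$ is prime, then $\phi$ is constant away from $\infty$. So $H$ fixes $\infty$, contrary to hypothesis.

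Now let $n$ be composite, with largest prime factor $r$. On $\mathrm{St}_p$ each $e_{p,x}$ has rank one, so its average over $x$ is the scalar $1/p$ by Schur's lemma. The group $H$ is transitive on every proper subproduct of $\prod\mathbb P^1(\mathbb F_p)$. Averaging over $H$ therefore gives
$$\|e_{r,\infty}\phi\|^2=\frac1r,\qquad\|\Pi_{n/r}\phi\|^2=\prod_{p\mid n/r}\Bigl(1-\frac1p\Bigr)\ge\prod_{i=2}^{r-1}\Bigl(1-\frac1i\Bigr)=\frac1{r-1}.$$
But $\Pi_n\phi=0$ says that $\Pi_{n/r}\phi=\Pi_{n/r}e_{r,\infty}\phi$, which has squared norm at most $1/r$. This is a contradiction. ∎

We now turn to an exceptional prime $q$. Let $\mathbb F$ be a field of characteristic not dividing $\#\mathcal G_q$ that contains the $\#\mathcal G_q$-th roots of unity. Say that an irreducible representation of $\mathcal G_q$ over $\mathbb F$ *has sign* $\varepsilon\in\{\pm1\}$ if:

- the scalars act trivially;
- no nonzero vector is fixed by $AU$;
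- some nonzero $A$-fixed vector $w$ satisfies $Sw=\varepsilon w$.

Let $Z_q^\varepsilon$ be the space of $\mathbb F$-valued functions $\Phi$ on ordered pairs of distinct points of $\mathbb P^1(\mathbb F_q)$ such that
$$\Phi(x',x)=\varepsilon\Phi(x,x'),\qquad\sum_{x'\ne x}\Phi(x,x')=0\ \text{ for all }x.$$
Every irreducible constituent of $Z_q^\varepsilon$ has sign $\varepsilon$. The third condition follows from Frobenius reciprocity, by evaluating at $(0,\infty)$. For the second, an $AU$-fixed $\Phi$ takes one value on the pairs $(\infty,b)$ and one value on pairs of finite points. The sum conditions force both values to vanish.

Let $Y_q$ be the $D_q$-module of $\mathbb F$-valued functions on $\mathbb P^1(\mathbb F_q)$ that are constant on classes. Fix a nontrivial character $\theta$ of $U\cong\mathbb F_q$, and put
$$\Lambda_q(\Phi)=\sum_{b\in\mathbb F_q}\theta(b)\Phi(\infty,b).$$
Then $\Lambda_q\circ e_\theta=\Lambda_q$.

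**Lemma 3.4.** *Let $\iota$ range over the $D_q$-equivariant linear maps $Y_q\to Z_q^\varepsilon$. For $\varepsilon=1$, the functionals $\Lambda_q\circ\iota$ span the dual of $Y_q$. For $\varepsilon=-1$, their span contains every functional that kills the constants.*

*Proof.* Let $\psi_0\in Y_q$ be nonzero, and nonconstant if $\varepsilon=-1$. We must find $\iota$ with $\Lambda_q(\iota\psi_0)\ne0$. In both cases there is a class $\mathcal C$ with
$$\alpha:=\psi_0(\infty)+\varepsilon\psi_0(\mathcal C)\ne0.$$

The group $D_q$ acts on $\mathbb P^1(\mathbb F_q)$ as the dihedral group acts on the vertices of a $(q+1)$-gon. So any two points are exchanged by some element. The stabilizer of $\infty$ acts through one involution, which has the form $b\mapsto b^*=b_0-b$.

Take $b_1,b_2\in\mathcal C\smallsetminus\{\infty\}$. There is a unique $D_q$-invariant function $h$ on pairs of distinct points with
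$$h(\infty,\cdot)=\mathbf 1_{b_1}+\mathbf 1_{b_1^*}-\mathbf 1_{b_2}-\mathbf 1_{b_2^*},$$
and $h$ is symmetric. Define
$$(\iota\psi)(x,x')=h(x,x')\bigl(\psi(x)+\varepsilon\psi(x')\bigr).$$
This map is $D_q$-equivariant. Since $\psi(b_1)=\psi(b_2)$ and $\psi(b_1^*)=\psi(b_2^*)$, the sum over $x'$ vanishes at $x=\infty$ for every $\psi\in Y_q$. By equivariance it vanishes for all $x$. So $\iota$ maps to $Z_q^\varepsilon$.

Finally, $\Lambda_q(\iota\psi_0)=F(b_1)-F(b_2)$, where
$$F(b)=\alpha\,\theta(b)+\beta\,\theta(b)^{-1},\qquad\beta=\theta(b_0)\bigl(\psi_0(\infty)+\varepsilon\psi_0(\mathcal C^*)\bigr).$$
Since $\alpha\ne0$ and $\theta$ is injective, $F$ takes each value at most twice. The set $\mathcal C\smallsetminus\{\infty\}$ has at least six elements, so we can choose $b_1,b_2$ with $F(b_1)\ne F(b_2)$. ∎

## 4. Differentials of rank zero

Let $Y/\mathbb Q$ be a smooth projective curve, not necessarily geometrically connected, and put $\Omega(Y)=H^0(Y_{\mathbb C},\Omega^1)$. Write $\Omega=\Omega_0\oplus\Omega_+$. Here $\Omega_0$ comes from the $\mathbb Q$-simple quotients of the Jacobian with finitely many rational points, and $\Omega_+$ from those of positive rank. This decomposition is defined over $\mathbb Q$ and is respected by correspondences defined over $\mathbb Q$.

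Let $f$ be a weight two newform, with associated abelian variety $A_f$. If $L(f,1)\ne0$, then $A_f(\mathbb Q)$ is finite, by Kato [Ka, Corollary 14.3] and Shimura [Sh]. The space $\Omega_+(X_1(n))$ is spanned by forms $f(d\tau)\,d\tau$ with $A_f$ of positive rank. Hence
$$\int_0^{i\infty}\omega=0\qquad\text{for all }\omega\in\Omega_+(X_1(n)).\tag{4.1}$$

Let $X(L)/\mathbb Q$ be the compactified moduli curve of pairs $(E,\alpha)$ with $\alpha:E[L]\cong(\mathbb Z/L)^2$, with no condition on the Weil pairing [DR]. The group $\mathcal G_L$ acts over $\mathbb Q$ by $g(E,\alpha)=(E,g\alpha)$, and $-1$ acts trivially. It acts on differentials by $g\omega=(g^{-1})^*\omega$. The group $A$ permutes the geometric components transitively.

We uniformize one component by sending $\tau$ to the curve $\mathbb C/(\mathbb Z+\mathbb Z\tau)$ with $\alpha((x-y\tau)/L)=\binom xy$. This map is $\mathrm{SL}_2(\mathbb Z)$-equivariant. Let $I$ be the image of the path from $0$ to $i\infty$. The chain
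$$\mathbf e=\sum_{a\in A}aI$$
plays the role of the winding element of Mazur and Merel [Me].

**Lemma 4.1.** *We have $\int_{g\mathbf e}\omega=0$ for all $g\in\mathcal G_L$ and $\omega\in\Omega_+(X(L))$.*

*Proof.* We may take $g=1$. The form $\sum_aa^*\omega$ descends to $A\backslash X(L)$. This curve classifies elliptic curves with a point of order $L$ and a complementary cyclic subgroup of order $L$. The rule
$$(E,P)\mapsto\bigl(E/\langle LP\rangle,\ P,\ E[L]/\langle LP\rangle\bigr)$$
defines a map $X_1(L^2)\to A\backslash X(L)$ over $\mathbb Q$, given by $\tau\mapsto L\tau$. Pull back along it and apply (4.1). ∎

We use the following standard consequence of Selberg's $3/16$ theorem [Lu, §§4.3–4.4]. There is an effective absolute constant $\kappa>0$ such that, for every $L$,
$$\max(\|Sw-w\|,\|Tw-w\|)\ge\kappa\|w\|\tag{4.2}$$
for every vector $w$ of a unitary representation of $\mathrm{SL}_2(\mathbb Z/L)$ without nonzero invariant vectors.

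**Proposition 4.2.** *Let $L=mN>(4\pi/\kappa)^2$, where $N>1$ is a product of distinct primes greater than $37$ and $\gcd(m,N)=1$. Let $\sigma=\sigma_m\otimes\bigotimes_{q\mid N}\sigma_q$ be an irreducible complex representation of $\mathcal G_L/\{\pm1\}$. Suppose that:*

- *$\sigma_m$ is a generic subrepresentation of $\mathcal V_m$;*
- *each $\sigma_q$ has a sign $\varepsilon_q$;*
- *if $m=1$, then $\prod\varepsilon_q=-1$.*

*Then $\sigma$ occurs in $\Omega_0(X(L))$.*

*Proof.* Let $\theta=\theta_m\prod\theta_q$ be the character of $U$ with $\theta(T)=e^{2\pi i/L}$.

*Step 1: a test vector.* Choose $A$-fixed unit vectors $w_q\in\sigma_q$ with $Sw_q=\varepsilon_qw_q$. The vector $e_Uw_q$ is fixed by $AU$, so it is zero. The other $q-1$ components of $w_q$ under $U$ are permuted transitively by $A$. Thus $\|e_{\theta_q}w_q\|^2=1/(q-1)$.

We have $\sigma_m\subset\mathcal V_{m,\chi}$ for some $\chi$. Let $w_m$ be the orthogonal projection of $\delta_\chi$ to $\sigma_m$. As $\sigma_m$ is generic, it contains the line $e_{\theta_m}\mathcal V_{m,\chi}$. Lemma 3.1 gives $\|e_{\theta_m}Sw_m\|=m^{-1/2}$. If $m>1$, then $e_{\theta_m}w_m=0$, because $U$ fixes $w_m$.

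Put $w=w_m\otimes\bigotimes w_q$. Then $w$ is $A$-fixed and $\|w\|\le1$. If $m=1$, then $(1-S)w=2w$. So in all cases
$$\|e_\theta(1-S)w\|\ge L^{-1/2}.\tag{4.3}$$

*Step 2.* Put $R=ST$, and write $\sigma^S,\sigma^R$ for the fixed spaces. We claim that $w\notin\sigma^S+\sigma^R$. Suppose instead that $w-w'\in\sigma^S$ with $Rw'=w'$. Then $Tw'=Sw'$, so
$$(1-S)w=(1-S)w'=(1-T)w'.$$
Since $\sigma$ is irreducible and generic, it has no nonzero $\mathrm{SL}_2$-invariant vector. By (4.2), $\|w'\|\le2/\kappa$. Hence
$$\|e_\theta(1-S)w\|=|1-e^{2\pi i/L}|\,\|e_\theta w'\|\le\frac{4\pi}{\kappa L}<L^{-1/2}.$$
This contradicts (4.3).

*Step 3.* By Manin's presentation [Man], the $\mathbb C[\mathcal G_L/\{\pm1\}]$-module $\mathcal H=H_1(X(L)(\mathbb C),\text{cusps};\mathbb C)$ is generated by $I$, with defining relations
$$(1+S)I=(1+R+R^2)I=0.$$
By Step 2 there is $w''\in\sigma$ orthogonal to $\sigma^S+\sigma^R$ but not to $w$. Then $I\mapsto w''$ defines an equivariant map $\mathcal H\to\sigma$. It sends $\mathbf e$ to $\#A\cdot e_Aw''$, which is nonzero because $w$ is $A$-fixed. So the $\sigma$-isotypic component $\mathbf e_\sigma$ of $\mathbf e$ is nonzero.

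The boundary of $\mathbf e$ is $\sum_aa\infty-\sum_aa0$. The first sum is fixed by $AU$, and the second by $A\cdot SUS^{-1}$. At any $q\mid N$, both groups map onto Borel subgroups of $\mathrm{PGL}_2(\mathbb F_q)$, so neither fixes a nonzero vector of $\sigma$. Thus $\mathbf e_\sigma$ has zero boundary and lies in $H_1(X(L)(\mathbb C),\mathbb C)$.

Now $\mathbf e_\sigma$ is a linear combination of the chains $g\mathbf e$. By Lemma 4.1 it annihilates $\Omega_+\oplus\overline{\Omega}_+$. So $\sigma$ occurs in the dual of $\Omega_0\oplus\overline{\Omega}_0$. The representation $\Omega_0$ is defined over $\mathbb Q$, so this dual is isomorphic to $\Omega_0^{\oplus2}$. ∎

## 5. Integrality of the $j$-invariant

**Proposition 5.1.** *Let $E/\mathbb Q$ be non-CM, with $N=N(E)>N_0:=\max\{M_0^{2M_0},(4\pi/\kappa)^2\}$. If $G_n$ is intransitive on $V_n$ for some $n$, then $j(E)\in\mathbb Z$.*

*Proof.* Suppose $v_\ell(j(E))<0$, and fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Over $\overline{\mathbb Q}_\ell$, the curve $E$ is a Tate curve, with parameter $q_E$ of valuation $-v_\ell(j(E))$.

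*Step 1: normalizations.* Replace $E$ by a curve in its finite $\mathbb Q$-isogeny class for which $v_\ell(q_E)$ is maximal. This does not change $N$, since a non-CM curve has no rational isogeny of prime degree greater than $37$ [Maz]. It also preserves the intransitivity hypothesis: if the curve changes, the new curve has a rational isogeny of prime degree. Now no subgroup $\mu_p\subset E[p]$ is defined over $\mathbb Q$, because $E/\mu_p$ has parameter $q_E^p$.

Let $n>1$ be the least essential integer, and let $m$ be its part supported on the primes at most $37$. Put $L=mN$. By Lemma 2.2, $m\mid M_0$ and $n\mid L$.

By Lemma 2.1(2), $\ell^2\equiv1\pmod N$, so $\ell>M_0^{M_0}$. Also $\ell\ge2q-1$ for every $q\mid N$. Therefore $\ell\nmid\#\mathcal G_L$. Choose $t_0$ with $t_0^L=q_E$. Since $N\mid v_\ell(q_E)$,
$$v_\ell(t_0)\ge\frac1m>\frac1{\ell-1}.\tag{5.1}$$

Let $\zeta=e^{2\pi i/L}$. Define $\alpha$ on $E[L]$ by $\alpha(\zeta^xt_0^{-y})=\binom xy$, and put $z=(E,\alpha)\in X(L)$. Let $G=G_L$, computed in this basis. The line $\infty$ mod $p$ is $\mu_p$, so $G$ does not fix it for any $p\mid L$.

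Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $t_0$ and the $\#\mathcal G_L$-th roots of unity. Let $\mathbb F$ be its residue field. The curve $X(L)$ has a smooth proper model $\mathcal X/\mathcal O$. Its completion along the cusp $c=i\infty$ is given by the Tate curve over $\mathcal O[[t]]$, where $t=e^{2\pi i\tau/L}$ [DR]. The point $z$ is the point $t=t_0$ of this residue disc.

Write expansions at $c$ as $\omega=\sum_{r\ge1}a_r(\omega)t^r\,dt/t$. Then $a_r(T\omega)=\zeta^{-r}a_r(\omega)$. Let $\theta=\theta_m\prod\theta_q$ be the character with $\theta(T)=\zeta^{-1}$. Then $a_1(e_\theta\omega)=a_1(\omega)$.

*Step 2: an invariant vector modulo $\ell$.* By Lemma 3.3 there is an orbit $O\subset V_n$ with $\Pi_n\mathbf 1_O\ne0$. In particular $\Pi_m\mathbf 1_O\ne0$. The faithful characters of $U\subset\mathcal G_m$ are Galois conjugate, so $e_{\theta_m}\mathbf 1_O\ne0$.

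A nonzero value of $m\,e_{\theta_m}\mathbf 1_O$ is a sum of at most $m$ roots of unity of order dividing $m$. Its norm has absolute value at most $m^m<\ell$, so it is an $\ell$-adic unit.

Let $\phi$ be the pullback of $\mathbf 1_O$ to $V_L$, with values in $\mathbb F$. We have shown that $e_{\theta_m}\phi\ne0$. The function $\phi$ is nonconstant and $G$-invariant. By Lemma 2.1(1),
$$\phi\in\mathbb F[V_m]\otimes\bigotimes_{q\mid N}Y_q.$$

If $m>1$, put $\varepsilon_q=1$ for all $q\mid N$. If $m=1$, then $\phi$ takes different values at two points that differ in just one coordinate $q_0$. In that case put $\varepsilon_{q_0}=-1$ and $\varepsilon_q=1$ for $q\ne q_0$. In both cases Lemma 3.4 provides $D_q$-equivariant maps $\iota_q:Y_q\to Z_q^{\varepsilon_q}$ with
$$\Bigl(e_{\theta_m}\otimes\bigotimes_q\Lambda_q\iota_q\Bigr)\phi\ne0.$$
The vector $(1\otimes\bigotimes\iota_q)\phi$ is $G$-invariant, since $G\subset\mathcal G_m\times\prod D_q$. It is not killed by $e_\theta$. So $e_\theta e_G$ is nonzero on some irreducible constituent $\bar\sigma$ of $\mathbb F[V_m]\otimes\bigotimes Z_q^{\varepsilon_q}$.

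*Step 3: an invariant differential.* Since $\ell\nmid\#\mathcal G_L$, reduction matches the irreducible representations in characteristic $0$ with those over $\mathbb F$. It preserves multiplicities, including those of restrictions to subgroups. The lift $\sigma$ of $\bar\sigma$ therefore satisfies the hypotheses of Proposition 4.2. (The element $-1\in G$ acts trivially because $e_G\bar\sigma\ne0$.) So $\sigma$ occurs in $\Omega_0(X(L))$.

Let $\mathcal L=\Omega_0\cap H^0(\mathcal X,\Omega^1)$. This is a saturated $\mathcal G_L$-stable submodule of $H^0(\mathcal X,\Omega^1)$, and $\mathcal L\otimes\mathbb F$ contains $\bar\sigma$. Hence there is a $G$-invariant $\omega_1\in\mathcal L$ such that $\eta=e_\theta\omega_1$ is nonzero on the special fibre.

*Step 4: making the first coefficient a unit.* For $r$ prime to $L$, consider the Hecke correspondence that sends $(E',\alpha')$ to the sum of its quotients by subgroups of order $r$, with the transported level structures. Let $\mathcal T_r$ be the pullback on differentials. It is defined over $\mathbb Q$ and commutes with $\mathcal G_L$. It preserves $\mathcal L$, since it comes from an endomorphism of the Jacobian, which has good reduction at $\ell$.

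On our component, the correspondence sends $\tau$ to the points
$$\operatorname{diag}(a,d)^{-1}\cdot\frac{a\tau+Lb}{d},\qquad ad=r,\quad b\bmod d.$$
For fixed $a$, the sum over $b$ contributes a series in $t^a$. Only $a=1$ contributes to the first coefficient, and we obtain
$$a_1(\mathcal T_r\omega)=a_r(d_r\omega).$$

The group $A$ is transitive on the components of the special fibre. By the $q$-expansion principle, $a_r(d_u\eta)$ is a unit for some $u\in(\mathbb Z/L)^\times$ and some $r\ge1$. From $Td_u=d_uT^u$ we get $Td_u\eta=\zeta^{-u}d_u\eta$, which forces $r\equiv u\pmod L$.

Put $\omega=\mathcal T_r\omega_1$. Then $\omega\in\mathcal L$ is $G$-invariant, and
$$a_1(\omega)=a_1(e_\theta\omega)=a_1(\mathcal T_r\eta)=a_r(d_r\eta)\in\mathcal O^\times.$$

*Step 5: the contradiction.* Let $J$ be the Jacobian of $X(L)$. The divisor $\sum_{g\in G}(gz-gc)$ has degree zero on each component. Let $\xi\in J(\overline{\mathbb Q})$ be its class. The divisor $\sum_{g\in G}gz$ is rational. So the conjugates of $\xi$ differ from $\xi$ by cuspidal classes, which are torsion by the Manin–Drinfeld theorem [Dr]. Thus a nonzero multiple of $\xi$ lies in $J(\mathbb Q)$.

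Let $\log_\omega:J(\overline{\mathbb Q}_\ell)\to\overline{\mathbb Q}_\ell$ be the $\ell$-adic logarithm attached to $\omega$. It is a homomorphism, it is functorial, and within a residue disc it is computed by termwise integration [Co]. Since $\omega\in\Omega_0$, it vanishes on $J(\mathbb Q)$. Using the $G$-invariance of $\omega$, we get
$$0=\log_\omega\xi=\#G\cdot\sum_{r\ge1}\frac{a_r(\omega)}r\,t_0^r.$$
For $r\ge2$, (5.1) gives $v_\ell(r)\le(r-1)/(\ell-1)<(r-1)v_\ell(t_0)$. So the first term has strictly smaller valuation than all the others, and the sum is nonzero. This is a contradiction. ∎

## 6. Runge's method and the proof of Theorem C

**Proposition 6.1.** *Let $E/\mathbb Q$ be non-CM with $j(E)\in\mathbb Z$, and suppose $n$ is its least essential integer greater than $1$. Then $\log|j(E)|\ll(n\log n)^{2/3}$.*

*Proof.* Write $E(\mathbb C)=\mathbb C/(\mathbb Z+\mathbb Z\tau)$ with $\tau$ in the standard fundamental domain, and put $y=\operatorname{Im}\tau$. Since $\log|j(E)|\ll y$, it suffices to bound $y$.

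*The Néron function.* Let $\lambda$ be the archimedean Néron function [Si, VI.3.4]. Let $P=(a\tau+b)/n$ be nonzero, with $0\le a<n$. Put $w=e^{2\pi iP}$ and $\mathsf q=e^{2\pi i\tau}$. Then
$$\lambda(P)=\pi yB_2(a/n)+r(P),$$
where $B_2$ is the second Bernoulli polynomial and
$$r(P)=-\log|1-w|-\sum_{k\ge1}\log\bigl|(1-\mathsf q^kw)(1-\mathsf q^k/w)\bigr|.$$

The function $r$ is even. For $a\le n/2$ we have $|1-w|\gg1/n$ and $|\mathsf q/w|\le|\mathsf q|^{1/2}\le|w|\le 1$. It follows that $|r(P)|\ll e^{-2\pi ya/n}\log n$. Hence
$$\sum_{P\ne0}r(P)^2\ll(n+n^2/y)\log^2n.\tag{6.1}$$

Since $j(E)\in\mathbb Z$, all non-archimedean Néron functions are nonnegative [Si, VI.4.1]. Torsion points have canonical height zero, so the sum of $\lambda$ over each Galois orbit in $E[n]\smallsetminus\{0\}$ is at most $0$. The distribution relation $\lambda(nz)=\sum_{P\in E[n]}\lambda(z+P)$ gives $\sum_{P\ne0}\lambda(P)=-\log n$ as $z\to0$. So every Galois-invariant function $\phi$ on $E[n]$ satisfies
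$$\Bigl|\sum_{P\ne0}\phi(P)\lambda(P)\Bigr|\le\max|\phi|\cdot\log n.\tag{6.2}$$

*The choice of $\phi$.* Let $V_d^*$ be the set of characters of $E[d]$ of order $d$. By Fourier transform, $G_d$ has equally many orbits on $E[d]$ and on its dual. By induction on $d$, it has equally many orbits on $V_d$ and on $V_d^*$. So it is intransitive on $V_n^*$ and transitive on each $V_{n/p}^*$.

Let $O\subset V_n^*$ be the orbit of the character $\xi_0(P)=e^{2\pi ia/n}$, and put $\rho=\#O/\#V_n^*$. We claim that $1-\rho\ge37^{-2}$. Choose a prime $p\mid n$. The complement of $O$ meets every fibre of $V_n^*\to V_{n/p}^*$. If $p\le37$, these fibres have at most $37^2$ elements. If $p>37$, Lemmas 2.1 and 2.2 show that the complement contains at least a sixth of each fibre. This proves the claim.

Put $f=\mathbf 1_O-\rho\mathbf 1_{V_n^*}$, a function on the dual of $E[n]$, and put $\phi(P)=\sum_\xi f(\xi)\xi(P)$. Then $\phi$ is Galois invariant and $\phi(0)=0$. By Parseval's identity, $\sum_P|\phi(P)|^2\le n^4$. The Fourier series of $B_2$ gives
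$$\sum_P\phi(P)B_2(a/n)=\frac{n^2}{\pi^2}\sum_{k\ge1}\frac{f(\xi_0^k)}{k^2}.$$
If $O$ is stable under all scalars, the last sum is at least $1-\rho\ge37^{-2}$. Otherwise some scalar translate of $O$ is disjoint from $O$. Then $\rho\le1/2$, and the sum is at least $1-\pi^2/12$. In both cases the left side is $\gg n^2$.

Combining this with (6.1), (6.2) and the Cauchy–Schwarz inequality, we obtain
$$y\ll\bigl(\sqrt n+n/\sqrt y\,\bigr)\log n.$$
Therefore $y\ll(n\log n)^{2/3}$. ∎

**Proof of Theorem C.** Let $k$ be the number of exceptional primes of $E$. Le Fourn's effective surjectivity theorem [LF, Theorem 5.2] bounds the product of the primes at which the image normalizes a Cartan subgroup; see also [Fu, Theorem 5.1]. The stable Faltings height is at most $h(j(E))/12+O(1)$, where $h$ is the logarithmic Weil height. The theorem thus gives
$$N\ll2^k\bigl(1+k+h(j(E))\bigr).$$
Exceptional primes exceed $2^5$, so $2^k\le N^{1/5}$.

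Suppose that $N>N_0$ and that some $G_n$ is intransitive on $V_n$. By Proposition 5.1, $j(E)\in\mathbb Z$. By Lemma 2.2 and Proposition 6.1, $h(j(E))\ll(N\log N)^{2/3}$. Hence
$$N^{4/5}\ll(N\log N)^{2/3}.$$
So $N$ is at most an effective constant $Q\ge N_0$.

If $E$ has a non-surjective prime $q>Q$, it follows that every $G_n$ is transitive on $V_n$. Complex conjugation sends some point of order $n$ to its negative. The Galois orbit of that point equals its $G_n$-orbit, so Galois itself is transitive. ∎

## 7. Proofs of Theorems A and B

Theorem C controls the large primes. The next result controls the remaining levels effectively. Let $S_2(n,\chi)\subset\Omega(X_1(n))=\Omega(X(n))^{AU}$ be the subspace on which the scalars act by $\chi$.

We use three known facts.

- The curve $X_0(n)$ has genus at most $1$ exactly when $n\le21$ or $n\in\{24,25,27,32,36,49\}$. All these $n$ divide $M$.
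- The group $J_1(n)(\mathbb Q)$ is finite for $n\le56$ with $n\ne37,43,53$ [DEHMZ, Theorem 3.1].
- The complex gonality of a modular curve is at least $7/800$ times its degree over the $j$-line [Ab].

**Proposition 7.1.** *Let $H\subset\mathcal G_n$ contain $-1$, and suppose $\Omega_0(X(n))^H=0$. If $H$ fixes a nonzero new function $\phi\in\mathcal V_{n,\chi}$, then $S_2(n,\chi)=0$ and $n\mid M$.*

*Proof.* We may assume $n\ge5$. The character $\chi$ is even.

*Step 1: $S_2(n,\chi)\subset\Omega_+$.* Otherwise $S_2(n,\chi)$ contains a newform $f$, of level dividing $n$, with $A_f$ of rank zero. Let $\omega$ be the level $n$ Fricke transform of the conjugate newform $\bar f$. Then $\omega\in S_2(n,\chi)\cap\Omega_0$, and its first coefficient at the cusp $0$ is nonzero. So $e_\theta S\omega\ne0$ for some faithful $\theta$.

There is an equivariant map $\beta:\mathcal V_{n,\chi}\to\Omega_0(X(n))$ with $\beta(\delta_\chi)=\omega$. By Lemma 3.1, $\ker\beta$ is not generic. So $\Pi_n$ and all its conjugates kill $\ker\beta$. But $\phi\in\ker\beta$, because $\Omega_0^H=0$. This contradicts Lemma 3.2.

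*Step 2: $J_1(n)(\mathbb Q)$ is finite.* Let $s$ be the order of $\chi$. The curve $Y=X_1(n)/\ker\chi$ is a cyclic cover of $X_0(n)$ of degree $s$. Let $\gamma$ generate its deck group. The $2s$ cusps $\gamma^i0$ and $\gamma^i\infty$ are distinct. Those in one of these two families are rational, and those in the other form a single Galois orbit [DEHMZ, §2].

Put $D=\prod_{p\mid s}(1-\gamma^{s/p})$. It maps $\Omega(Y)$ into the sum of the spaces $S_2(n,\chi')$ with $\chi'$ conjugate to $\chi$. This sum lies in $\Omega_+$, by Step 1 and because $\Omega_+$ is defined over $\mathbb Q$. By (4.1) and Abel's theorem, the nonzero divisor $D((\infty)-(0))$ is principal. There are three cases.

(a) *$s$ is $1$ or a prime power.* If $s=1$, then $Y$ has genus $0$. Otherwise $(\infty)+(\gamma'0)\sim(\gamma'\infty)+(0)$ for some deck transformation $\gamma'\ne1$. If $Y$ had genus at least $2$, it would be hyperelliptic, and its hyperelliptic involution would exchange $\infty$ and $\gamma'0$. That involution is defined over $\mathbb Q$, while exactly one of these cusps is rational. So $Y$, and hence $X_0(n)$, has genus at most $1$.

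(b) *$n$ is prime and $s>1$.* Some pointwise power of $\phi$ has central character of prime order. This power is nonzero and $H$-invariant. It has mean zero, so it is new. Applying Step 1 and (a) to it shows that $X_0(n)$ has genus at most $1$.

(c) *$n$ is composite and $s$ has $k\ge2$ distinct prime factors.* Then $Y$ has gonality at most $2^k\le2s/3$. Its degree over the $j$-line is $s\,n\prod_{p\mid n}(1+1/p)$. The gonality bound gives $n\prod_{p\mid n}(1+1/p)\le76$. For composite $n$, this forces $n\le56$.

In each case $J_1(n)(\mathbb Q)$ is finite.

*Step 3.* Now $\Omega_+(X_1(n))=0$, so $S_2(n,\chi)=0$ by Step 1. The Chevalley–Weil formula for $Y\to X_0(n)$ gives $\dim S_2(n,\chi)\ge g(X_0(n))-1$. Thus $X_0(n)$ has genus at most $1$, and $n\mid M$. ∎

**Definition of $\Sigma$.** Put $M_1=\prod_{p\le Q}p^9$. Let $H\subset\mathcal G_{M_1}$ range over the subgroups that contain $-1$ and have surjective determinant, and put $X_H=H\backslash X(M_1)$. Map $X_H$ to its Jacobian by $z\mapsto[(\deg\mathfrak c)z-\mathfrak c]$, where $\mathfrak c$ is the divisor of cusps. Decompose the Jacobian, up to isogeny, into $\mathbb Q$-simple quotients $B$. Each map $X_H\to B$ is nonconstant.

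Let $\Sigma$ consist of the thirteen rational CM $j$-invariants, together with the $j$-invariants of the non-cuspidal points of the sets $X_H(\mathbb Q)$ that map to $B(\mathbb Q)_{\rm tors}$ for some $B$.

This set is finite. It is effectively computable, because modular curves, isogeny decompositions [GR], rational torsion subgroups and finite fibres are computable. No rank needs to be determined. If $\Omega_0(X_H)\ne0$, then some $B$ has rank zero, and $\Sigma$ contains the $j$-invariant of every non-cuspidal rational point of $X_H$.

**Corollary 7.2.** *Let $E/\mathbb Q$ have $j(E)\notin\Sigma$. If $G_n$ fixes a nonzero new function in $\mathcal V_{n,\chi}$, then $n\mid M$ and $S_2(n,\chi)=0$.*

*Proof.* The curve $E$ gives a rational point on $X_H$ for $H=G_{M_1}$. So $\Omega_0(X_H)=0$, and hence $\Omega_0(X(d))^{G_d}=0$ for every $d\mid M_1$. Proposition 7.1 proves the claim when $n\mid M_1$.

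Since $M\mid M_1$, it remains to show that every essential integer divides $M$. Let $n$ be the least one that does not. By Theorem C and Lemma 2.2(1), no prime greater than $Q$ divides $n$. No sixth power of a prime divides $M$, so Lemma 2.2(2) with $a=5$ gives $p^{10}\nmid n$ for every $p$. Thus $n\mid M_1$, and then $n\mid M$, a contradiction. ∎

**Proof of Theorem A.** Write $Y=X_1(n)/\Delta$, where $-1\in\Delta\subset(\mathbb Z/n)^\times$. Choose $E/\mathbb Q$ with $j(E)=j(x)$, and a level $n$ structure $\alpha$ on it. For $v\in V_n$, define
$$\pi_v:X(n)\to Y,\qquad(E',\alpha')\mapsto(E',\alpha'^{-1}v).$$
This map depends only on the class of $v$ in $V_n/\Delta$. Since $j(E)\ne0,1728$, the point $x$ corresponds to a $G_n$-orbit $O\subset V_n/\Delta$. Consider the family of effective divisors
$$D(z)=\sum_{v\in O}\pi_v(z),\qquad z\in X(n)(\mathbb C).$$
Its member at $z=(E,\alpha)$ is $x$.

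Fix $\omega\in\Omega(Y)$. The map $\mathcal V_n\to\Omega(X(n))$ given by $\phi\mapsto\sum_v\phi(v)\pi_v^*\omega$ is equivariant. For $d\mid n$, it sends the generator $\delta_\chi$ of $\mathcal V_{d,\chi}$ into $S_2(d,\chi)$. So it kills $\mathcal V_{d,\chi}$ whenever $S_2(d,\chi)=0$. By (2.1) and Corollary 7.2, it kills every $G_n$-invariant function. In particular,
$$\sum_{v\in O}\pi_v^*\omega=0.$$

This holds for every $\omega$, so the map $z\mapsto[D(z)]\in\operatorname{Pic}(Y_{\mathbb C})$ has zero derivative. It is therefore constant on the component containing $(E,\alpha)$. The divisor $D(z)$ itself varies, since it lies over $j(z)$. Hence $h^0(Y,x)\ge2$. ∎

**Proof of Theorem B.** (1) Choose $E/\mathbb Q$ with $j(E)=j(x)$. By (2.1) and Corollary 7.2, every $G_n$-orbit in $V_n$ is the full preimage of an orbit in $V_{\gcd(n,M)}$. So $x$ is the whole fibre of $f$ over $f(x)$. This fibre is reduced because $j(x)\ne0,1728$, and the degree formula follows.

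(2) Let $E_0/\mathbb Q$ be non-CM. If $j(E_0)\notin\Sigma$, we have just seen that every $G_n$-orbit has at least $\#V_n/M^2$ elements. For each of the finitely many non-CM values in $\Sigma$, fix one curve over $\mathbb Q$. Its adelic Galois image has finite, effectively bounded index [Se2], [Lo]. The groups $G_n$ are unchanged by quadratic twisting. So in all cases every orbit has size $\gg\#V_n\ge6n^2/\pi^2$.

Thus every non-CM, non-cuspidal point of $X_1(n)$ with rational $j$-invariant has degree $\gg n^2$. A point of order $n$ in $E(F)$ gives such a point of degree at most $[F:\mathbb Q]$. This proves the bound on the exponent. The second bound follows because $\#E(F)_{\rm tors}\le(\exp E(F)_{\rm tors})^2$. ∎
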